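# Class S conformal blocks and quasi-modular forms

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Global Miura fields. 3. Conformal blocks and quantum periods. 4. Transformations of the free energies. 5. Anti-holomorphic completion. 6. Relating to Virasoro blocks. 7. The conifold limit. Appendix A. Existence of blocks.

## 1. Introduction

Conformal blocks are defined as power series in sewing parameters, and the definition says little about their sums. When the conformal weights are large, however, the series appear to resum into modular objects. The first instance is the one-point Virasoro block on a torus. After a suitable normalization, the coefficient of the inverse internal weight in its logarithm is a multiple of the Eisenstein series $E_2$ [KT, BFGLP].

By the AGT correspondence [AGT], conformal blocks are the partition functions of Gaiotto's theories of class S [Ga]. The proposal of Krefl–Walcher and Huang–Kashani-Poor–Klemm [KW, HKK] therefore predicts three properties for every Riemann surface and every central charge: quasi-modularity, a refined holomorphic anomaly equation, and a gap at conifold points. In this paper we prove this prediction.

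We need some notation. Fix $\kappa\in\mathbb C^*$ and put
$$\epsilon_1=\hbar\kappa,\quad \epsilon_2=-\hbar/\kappa,\quad \epsilon=\epsilon_1+\epsilon_2,\quad c=1-6\epsilon^2/\hbar^2,\quad \Delta(a)=(a^2-\epsilon^2/4)/\hbar^2 .$$
Let $\Sigma$ be a curve of genus $g$ with $n$ punctures, sewn from three-punctured spheres with parameters $q_e$. Let $\mathfrak F=1+O(q)$ be its Virasoro block with external weights $\Delta(m_x)$ and internal weights $\Delta(a_e)$. We assume that all $a_e,m_x$ are non-zero, and that $\mu_1\pm\mu_2\pm\mu_3\ne0$ for the three momenta $\mu_i$ of each sphere. Put
$$G(x)=-\frac{1}{4\sinh(\epsilon_1\partial_x/2)\sinh(\epsilon_2\partial_x/2)}\log x,\qquad \partial_x^{-2}\log x:=\tfrac12x^2\log x-\tfrac34x^2 .$$
Up to a quadratic polynomial, this is the asymptotic series of Barnes' function $\log\Gamma_2(x+\epsilon/2)$. The partition function is defined by
$$\log Z=\sum_e\Delta(a_e)\log q_e+\log\mathfrak F+\sum_{\rm spheres}\sum_{\pm,\pm}G(\mu_1\pm\mu_2\pm\mu_3)-\sum_e\sum_\pm G(2a_e\pm\epsilon/2).\tag{1.1}$$

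Let $\mathcal B$ be the affine space of quadratic differentials $\varphi$ on $\Sigma$ with double poles of leading coefficients $m_x^2$. The $a_e$ will be periods of $y=\sqrt\varphi$, and hence local coordinates on $\mathcal B$. If $\varphi$ has simple zeros, then $T_\varphi\mathcal B$ is a Lagrangian subspace of the odd homology of the curve $y^2=\varphi$. A *polarization* is a complementary Lagrangian subspace. Polarizations form an algebraic affine bundle $\mathcal P$, whose fiber coordinates $S^{ij}$ play the role of $E_2$. A tensor on $\mathcal B$ that depends on the polarization is *quasi-modular* if it is regular algebraic on $\mathcal P$.

**Theorem 1.1.** *For every $g$, $n$, $\kappa$ and every pants decomposition, $\log Z=\sum_{k\ge0}\hbar^{2k-2}F_k$, where the $q$-series in each $F_k$ converges near $q=0$. Moreover:*

1. *For $s\ge1$ and $2k-2+s>0$, the tensor $\partial_a^sF_k$ is the value of a quasi-modular tensor $\mathsf F_{k,s}$ at the polarization spanned by the pants curves. The $\mathsf F_{k,s}$ depend holomorphically on $\Sigma$ and do not depend on the pants decomposition.*
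2. *The series $\mathsf F_k(v)=\sum_s\mathsf F_{k,s}(v,\dots,v)/s!$ satisfy, in all positive degrees in $v$, the holomorphic anomaly equation*
$$\frac{\partial\mathsf F_k}{\partial S^{ij}}=\frac12\Big(\partial_{v_i}\partial_{v_j}\mathsf F_{k-1}+\sum_{l=0}^k\partial_{v_i}\mathsf F_l\,\partial_{v_j}\mathsf F_{k-l}\Big).\tag{1.2}$$
3. *At a conifold point with vanishing period $t$, in an adapted polarization, the free energy is $G(t)$ plus a series with holomorphic coefficients (see Section 7).*

It follows that the blocks of any two pants decompositions are related by analytic continuation and a formal Fourier transform (Corollary 6.3). If $n=0$, then (1) and (2) also hold for the undifferentiated $F_k$, $k\ge2$. If $n>0$, we make no claim about the terms independent of $a$. All our statements concern formal series in $\hbar$.

### 1.1. Relation to earlier work

The anomaly equation originates in [BCOV]. Its interpretation as a change of polarization of a wave function is due to Witten [Wi] and Aganagic–Bouchard–Klemm [ABK]. For the one-punctured torus and the four-punctured sphere, the refined equation and the Fourier transform property were studied in [HKK, KT, BFGLP, GMM, Ne].

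For the unrefined topological recursion, the anomaly equation was proved by Eynard–Mariño–Orantin [EMO], and the gap for the Painlevé I curve by Iorgov–Iwaki–Lisovyy–Zhuravlov [IILZ]. Recursive constructions at general central charge appear in [BE, KO]. We do not use these recursions.

The closest method is that of Hao–Neitzke [HN]. They construct $c=1$ Virasoro blocks from Heisenberg blocks on a double cover, on which the periods of the current act as position and momentum operators. They point out the obstacle at other central charges: the free field realization is not Weyl invariant.

We show that, in the expansion around a spectral curve, the failure of Weyl invariance is a total derivative. Thus the periods of the free field act on the conformal blocks and satisfy exact Heisenberg relations. This argument works in any rank.

**Theorem 1.2.** *Let $\mathfrak g$ be any simple Lie algebra. Consider its principal $W$-algebra at any non-critical level, on any curve with $2g-2+n>0$ and with regular semisimple masses. The free energies of its conformal blocks, defined in Section 4, have quasi-modular derivatives, satisfy (1.2), and have the gap.*

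The precise statements are Theorems 5.1 and 7.1. Theorem 1.1 follows from them once the free energies for $\mathfrak{sl}_2$ are identified with (1.1). This is done in Theorem 6.2.

## 2. Global Miura fields

In this section we express the free field through the $W$-algebra on each sheet of the cameral curve, and we compare the sheets.

### 2.1. Basic set-up

**2.1.1. The Hitchin base.** Let $\mathfrak h$ be the Cartan subalgebra, with an invariant form that is positive on the real span of the roots. Let $W$ be the Weyl group and $P_1,\dots,P_r$ basic invariants, of degrees $d_i$, with $P_1(y)=\frac12(y,y)$. Let $D\subset\Sigma$ be the set of punctures, and fix regular elements $m_x\in\mathfrak h$ for $x\in D$.

The Hitchin base $\mathcal B$ consists of the tuples $\varphi=(\varphi_i)$, where $\varphi_i\in H^0(K^{d_i}(d_iD))$ has leading coefficient $P_i(m_x)$ at $x$. It is an affine space over $H^0(E)$, where
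$$E=\bigoplus_iK^{d_i}((d_i-1)D).$$
We have $H^1(E)=0$ for degree reasons. Put $N=\dim\mathcal B$.

The equations $P_i(y)=\varphi_i$ define the cameral curve $\widetilde\Sigma$, with its equivariant $\mathfrak h$-valued form $y$. We call $\varphi$ *regular* if, at each branch point, only one pair of roots $\pm\alpha$ vanishes and $(\alpha,y)^2$ has a simple zero on $\Sigma$.

Assume that $\varphi$ is regular. Let $\Sigma^\circ$ be the complement of $D$ and the branch points. It carries a local system $\underline{\mathfrak h}$, and equivariant forms can be integrated over $H_1(\Sigma^\circ,\underline{\mathfrak h})$. The quotient of this group by the small loops is the symplectic space $H_\varphi=H_1(\widetilde\Sigma,\mathfrak h)_W$.

The map $v\mapsto\partial_vy=(dP_y)^{-1}v$ identifies $T_\varphi\mathcal B$ with the equivariant holomorphic forms on $\widetilde\Sigma$. At a branch point, this is seen by using $(\alpha,y)^2$ and the component of $y$ orthogonal to $\alpha$ as coordinates on $\mathfrak h/W$. We embed $T_\varphi\mathcal B$ in $H_\varphi$ by
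$$\gamma\cdot v=\frac1{2\pi i}\int_\gamma\partial_vy .$$
By Riemann's bilinear relations the image is Lagrangian. Its complex conjugate and all real Lagrangian subspaces are polarizations.

Given a polarization $A$, choose a symplectic basis $A_i,B_i$ with $A_i\in A$. Represent it by cycles on $\Sigma^\circ$ and extend it flatly. Then
$$a_i=\frac1{2\pi i}\int_{A_i}y$$
are local coordinates on $\mathcal B$. With $b_i=\int_{B_i}y$, $\partial_i=\partial/\partial a_i$, and summation over repeated indices, we have
$$\partial_ib_j=2\pi i\,\tau_{ij},\qquad \partial_i=B_i-\tau_{ij}A_j\ \text{ in } H_\varphi.\tag{2.1}$$

**2.1.2. The $W$-algebra.** Let $\Pi$ be the Heisenberg vertex algebra of an $\mathfrak h$-valued field $\beta$, with
$$(h,\beta(z))(h',\beta(w))\sim(h,h')(z-w)^{-2}.$$
Its elements are differential polynomials in $\beta$, and "degree" will mean polynomial degree. For a root $\alpha$ put
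$$\varrho_\alpha=\Big(\frac\kappa{|\alpha|^2}-\frac1{2\kappa}\Big)\alpha,\qquad \varrho=\sum_{\alpha>0}\varrho_\alpha .$$
We use the following properties of the Miura embedding $\mathcal W\subset\Pi$ of the principal $W$-algebra at shifted level $\kappa^2$ (see [FB, Ch. 15] and [ACL]).

- **(W1)** $\mathcal W$ is freely generated by fields $T_i=P_i(\beta)+(\text{lower degree})$ of conformal weight $d_i$. The conformal vector is $T=T_1=\frac12(\beta,\beta)+(\varrho,\partial\beta)$.
- **(W2)** For each simple root $\alpha$ we have $\mathcal W\subset{\rm Vir}_\alpha\otimes\Pi_{\alpha^\perp}$, where ${\rm Vir}_\alpha$ is generated by the part of $T$ along $\alpha$.
- **(W3)** The automorphism $\beta\mapsto-w_0\beta$ preserves $\mathcal W$. Here $w_0$ is the longest element of $W$.

For generic $\kappa$, (W2) and (W3) follow from the description of $\mathcal W$ by screening operators. They persist for all $\kappa$, since the generators can be chosen polynomial in $\kappa^{\pm1}$.

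Let $\mathcal W_\hbar$ be the $\mathbb C[\hbar]$-span of the elements $\hbar^{\deg X}X$, $X\in\mathcal W$. The derivatives of the $P_i(\beta)$ are algebraically independent. Hence the ordered monomials in the derivatives of $U_i=\hbar^{d_i}T_i$ form a basis of $\mathcal W_\hbar$.

### 2.2. Inverting the Miura map

Let $\mathcal V$ be the sheaf on $\Sigma$ attached to $\mathcal W[\hbar^{\pm1}]$ [FB, Ch. 6]. In a coordinate $z$ it is the vertex algebra $\mathcal O\otimes\mathcal W[\hbar^{\pm1}]$, with translation operator $\partial=\partial_z+L_{-1}$. For any $\varphi\in\mathcal B$, put
$$u_i=(U_i-\varphi_i)/\hbar .$$
Over $\Sigma\setminus D$, let $\mathcal V_\varphi$ be the $\mathcal O[\hbar]$-span of the ordered monomials in the $\partial^lu_i$. By Wick's formula,
$$u_{i(l)}u_j\in\mathcal W_\hbar\subset\mathcal O+\hbar\mathcal V_\varphi\qquad(l\ge0),\tag{2.2}$$
and this product has degree less than $d_i+d_j$. The usual straightening argument then shows that $\mathcal V_\varphi$ is a vertex subalgebra.

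For $l>0$ the conformal weight of $L_lT_i$ is less than $d_i$, so $L_lU_i\in\hbar\mathcal W_\hbar$. Therefore $\mathcal V_\varphi$ is independent of the coordinate, and $u_i$ transforms as a $d_i$-differential modulo $\mathcal O+\hbar\mathcal V_\varphi$.

Given a local sheet $p$ of $\widetilde\Sigma$, define $\Pi_y$ in the same way from $j=\beta-y(p)/\hbar$. Hats will denote $\hbar$-adic completions.

**Lemma 2.1.** *Away from the branch points, the Miura map induces an isomorphism $\widehat{\mathcal V}_\varphi\cong\widehat\Pi_y$. Near a point where no root other than the simple root $\pm\alpha$ vanishes on $y$, it identifies $\widehat{\mathcal V}_\varphi$ with the analogous completion of ${\rm Vir}_\alpha\otimes\Pi_{\alpha^\perp}$.*

*Proof.* Modulo $\hbar$ and scalars, $u_i$ maps to $(dP_i(y),j)$. Since $dP_y$ is invertible, the map is bijective modulo $\hbar$, as one sees by filtering by the number of factors. Both sides are free over $\mathcal O[\hbar]$, so the first claim follows. The second is proved in the same way, because $\mathfrak h/\langle s_\alpha\rangle\to\mathfrak h/W$ is étale at such a point. ∎

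Let $J^p\in\widehat{\mathcal V}_\varphi\otimes\mathfrak h$ be the preimage of $\hbar\beta$. Its coefficients are meromorphic on $\widetilde\Sigma$.

When $\varphi$ varies, let $\nabla$ be the derivative for which the elements of $\mathcal W$ and $\Pi$ are constant. Thus $\nabla_vu_i=-\partial_v\varphi_i/\hbar$. The operator $\hbar\nabla$ extends to the completions and commutes with the Miura map. Hence
$$\nabla J^p=0.\tag{2.3}$$

### 2.3. Changing the sheet

In rank one, the passage between the two sheets is a local form of the Liouville reflection [ZZ]. The next statement is a quantum analogue of the fact that the even part of a WKB solution of the Riccati equation is a derivative.

**Proposition 2.2.** *Over any coordinate chart, and for any $w\in W$, we have*
$$w^{-1}J^{wp}=J^p+2\hbar\sum_{\alpha>0,\ w\alpha<0}\varrho_\alpha\,\partial\log(\alpha,y)+\hbar\,\partial Y_w,$$
*where $Y_w$ is a section of $\widehat{\mathcal V}_\varphi\otimes\mathfrak h$ that is single-valued on the unramified part of $\widetilde\Sigma$.*

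*Proof.* By induction on the length, we may assume that $w$ is a simple reflection $s_\alpha$. By Lemma 2.1, both Miura maps factor through the same completion of ${\rm Vir}_\alpha\otimes\Pi_{\alpha^\perp}$. So the components orthogonal to $\alpha$ agree.

We are reduced to one boson, with $T=\frac12\beta^2+\varrho\,\partial\beta$. We work over the differential ring $\mathbb C[y^{\pm1},y',y'',\dots]$. Let $J^\pm$ be the fields on the sheets $\pm y$, and write
$$X=J^++J^-=\sum_{k\ge1}\hbar^kX_k\in\widehat\Pi_y .$$
Each $X_k$ is a differential polynomial in $j$. It is homogeneous of degree $1-k$ in $y$ and its derivatives, because the construction commutes with rescaling $(\hbar,y)$. Comparing $u\equiv yj+\varrho y'\pmod\hbar$ on the two sheets gives $X_1=-2\varrho y'/y$.

The zero modes of $J^+$ and $J^-$ act trivially, since each field is a Heisenberg generator of the whole algebra. Skew-symmetry now gives
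$$0=X_{(0)}j=\partial\,\frac{\delta X}{\delta j}.$$
So each variational derivative $\delta X_k/\delta j$ is a number. It vanishes by homogeneity for $k\ge2$, and by inspection for $k=1$.

Equation (2.3) says that $\hbar\,\partial X/\partial y^{(l)}=\partial X/\partial j^{(l)}$ for all $l$. Hence $\delta X/\delta y=0$. By Euler's identity, $(1-k)X_k$ equals $y\,\delta X_k/\delta y$ modulo total derivatives. Therefore $X_k$ is a total derivative for $k\ge2$. ∎

Put $\mathcal J=|W|^{-1}\sum_ww^{-1}J^{wp}$. Each positive root is made negative by half of $W$, so
$$\mathcal J=J^p+\hbar\sum_{\alpha>0}\varrho_\alpha\,\partial\log(\alpha,y)+\hbar\,\partial Y.\tag{2.4}$$
The field $\mathcal J$ is $W$-equivariant and its zero mode acts trivially. The anomalous terms in the transformation law of $J^p$, and in its product with $T$, are scalar multiples of $\varrho$. They cancel in the average. Thus $\mathcal J$ is a global 1-form, and
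$$T(w)\mathcal J(z)\sim\partial_z\big(\mathcal J(z)/(w-z)\big).\tag{2.5}$$

## 3. Conformal blocks and quantum periods

### 3.1. Blocks at a point of the Hitchin base

For $X\in\mathcal W_\hbar$ of conformal weight $d$, let $\chi_x(X)\in\mathbb C[\hbar]$ be the eigenvalue of $X_{(d-1)}$ on the highest vector of the Fock module with $\beta_0=m_x/\hbar+\varrho$. By (W2), it is $W$-invariant in $m_x$.

A *block at $\varphi$* is a system of correlators $\lambda(X_1(z_1)\cdots X_s(z_s))$, $s\ge0$, of sections of $\mathcal V_\varphi$, with values in $\mathbb C[[\hbar]]$. They are required to be symmetric, $\mathcal O[\hbar]$-multilinear, and coefficientwise holomorphic for distinct $z_i\notin D$. In addition:

- **(B1)** Inserting $1$ has no effect, and inserting $\partial X$ differentiates the insertion of $X$. The expansion as $z_1\to z_2$ is obtained by inserting $\sum_l(z_1-z_2)^{-l-1}(X_{1(l)}X_2)(z_2)$.
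- **(B2)** If $\zeta$ is a coordinate at $x\in D$ and $X\in\mathcal W_\hbar$ has weight $d$, then $\zeta^d\lambda(X(\zeta)\cdots)=\chi_x(X)\lambda(\cdots)+O(\zeta)$.

Correlators extend to $\widehat{\mathcal V}_\varphi[\hbar^{-1}]$. We write $\lambda(\emptyset)$ for the correlator with $s=0$, and $\mathcal C_\varphi$ for the space of blocks.

Let $\omega^k_s$ be the coefficient of $\hbar^k$ in the collection $\lambda(u_{i_1}(z_1)\cdots u_{i_s}(z_s))$. By (B1) these coefficients determine $\lambda$. Each lies in a fixed finite-dimensional space of meromorphic functions. So $\mathcal C_\varphi$ is *linearly compact*, that is, a closed subspace of a product of finite-dimensional spaces. Recall that a continuous linear map between such spaces has closed image, and is a homeomorphism if it is bijective.

We order the pairs $(k,s)$ lexicographically. The following observation will be used repeatedly.

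**(T)** *The singular parts of $\omega_s^k$, viewed as a section of $E^{\boxtimes s}$, and its failure to transform as such a section, are linear expressions in earlier coefficients. So is the difference between inserting $(\mathcal J-y)/\hbar$ and inserting $(dP_y)^{-1}u$.*

This follows from (2.2), (B2), the transformation law of $u_i$, and the proof of Lemma 2.1. In particular, the first non-zero coefficient of a block lies in ${\rm Sym}^sH^0(E)$.

**Proposition 3.1.** *There is a closed $\mathbb C[[\hbar]]$-submodule $\mathcal C'\subset\mathcal C_\varphi$ with the following properties.*

(a) *Every non-zero element of ${\rm Sym}^sH^0(E)$ occurs as the first non-zero coefficient $\omega^0_s$ of some $\lambda\in\mathcal C'$.*

(b) *If $p$ is the sheet on which $y$ has residue $m_x$, then $\lambda(J^p(\zeta)\cdots)=\zeta^{-1}(m_x+\hbar\varrho)\lambda(\cdots)+O(1)$ for all $\lambda\in\mathcal C'$.*

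We prove this in Appendix A.

### 3.2. Quantum periods

For $\gamma\in H_1(\Sigma^\circ,\underline{\mathfrak h})$, put
$$(P_\gamma\lambda)(\cdots)=\frac1{2\pi i\hbar}\int_\gamma\lambda\big((\mathcal J-y)(z)\cdots\big).$$
The integrand has no residue at the other insertions, so the contour may be moved freely across them. Hence $P_\gamma\lambda$ is again a block, and $P_\gamma$ is a continuous operator on $\mathcal C_\varphi$.

**Lemma 3.2.** $[P_\gamma,P_\delta]=(\gamma\cdot\delta)/2\pi i$.

*Proof.* Take the cycles transversal. The order of integration matters only near a crossing. Let $h,h'$ be the coefficients of the cycles there.

By (2.4), $(\mathcal J-y)/\hbar$ is locally $j$ plus a total derivative. Since $j_{(0)}=0$, the integrand has the form
$$\partial_z\partial_w\big((h,h')\lambda(\cdots)\log(z-w)+M(z,w)\big),$$
where $M$ is meromorphic with poles only on the diagonal. In either order of integration, $M$ contributes the same four corner values.

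For the logarithm, take the segments $[-1,1]$ and $[-i,i]$. The two iterated integrals are $\pi i$ and $-\pi i$, so they differ by $2\pi i$. ∎

Fix a polarization $A$. The operators $\hat x_i=P_{A_i}$ commute.

**Theorem 3.3.** *The map $\Phi(\lambda)=(e^{x_i\hat x_i}\lambda)(\emptyset)$ is a homeomorphism $\mathcal C_\varphi\to\mathbb C[[x_1,\dots,x_N,\hbar]]$. Moreover, $\mathcal C'=\mathcal C_\varphi$.*

*Proof.* Let $\omega_s^k$ be the first non-zero coefficient of $\lambda$. By (T), the first term of $\Phi(\lambda)$ is $\hbar^k$ times the polynomial of degree $s$ formed by the iterated $A$-periods of $\omega_s^k$. The $A$-periods identify $H^0(E)$ with $\mathbb C^N$, so $\Phi$ is injective.

By Proposition 3.1(a) and triangularity, $\Phi(\mathcal C')$ is dense. It is also closed. ∎

**Lemma 3.4.** *The forms $\lambda((\mathcal J-y)(z)\cdots)$ on $\widetilde\Sigma$ have no residues and are regular over $D$. In particular, $P_\gamma$ depends only on the class of $\gamma$ in $H_\varphi$.*

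*Proof.* The space $\mathcal C_\varphi$ depends only on the $W$-orbits of the masses. So Proposition 3.1(b) holds for every block and on every sheet. Averaging over the sheets proves the claim over $D$.

At a ramification point we may assume, by equivariance, that the vanishing root $\alpha$ is simple. The residue is $s_\alpha$-invariant, so it suffices to pair it with $h\in\alpha^\perp$. In (2.4), the term $(h,J^p)$ is regular by Lemma 2.1. The logarithmic term of $\alpha$ drops out, the other logarithmic terms are regular, and $\partial Y$ has no residue. ∎

### 3.3. The normalized block

By Theorem 3.3 there is a unique block $\lambda^A$ with
$$P_\gamma\lambda^A=0\quad(\gamma\in A),\qquad \lambda^A(\emptyset)=1 .$$
We write $\langle\cdots\rangle$ for its correlators, and $\langle O\rangle=(O\lambda^A)(\emptyset)$ for an operator $O$.

**Lemma 3.5.** *The series $\langle\mathcal J(z)\rangle$ is even in $\hbar$.*

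*Proof.* Let $\iota$ be the substitution $\hbar\mapsto-\hbar$, $\beta\mapsto-w_0\beta$. It fixes $T$ and sends $\hbar\beta$ to $w_0\hbar\beta$. By (W3) it preserves $\mathcal W_\hbar$, on which it acts trivially modulo $\hbar$. Hence it preserves $\mathcal V_\varphi$.

We have $\iota J^p=w_0J^{w_0p}$, so $\iota\mathcal J=\mathcal J$. Since $\chi_x$ is $W$-invariant, $(\lambda^A\circ\iota)|_{\hbar\to-\hbar}$ is a block satisfying the conditions that define $\lambda^A$. ∎

**Lemma 3.6.**

(a) *The coefficients of $\lambda^A$ depend holomorphically on $(\Sigma,D,\varphi,A)$.*

(b) *They extend holomorphically to a non-regular $\varphi_0$, provided that the contours $A_i$ stay away from the branch points and $da:H^0(E)\to\mathbb C^N$ remains invertible.*

(c) *For fixed $(\Sigma,D,m)$, they are regular algebraic in $(\varphi,A)\in\mathcal P$.*

Here $\mathcal P$ gets its algebraic structure from the de Rham cohomology of the family of cameral curves.

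*Proof.* Use induction on $(k,s)$, and view $\omega_s^k$ as a function of $z_1$. By (T), it solves a Mittag-Leffler problem for $E$ whose data are already known. Since $H^1(E)=0$, this problem has, locally in the parameters, a solution depending holomorphically on them. In case (c) the solution can be chosen algebraic.

The remaining element of $H^0(E)$ is fixed by the conditions $P_{A_i}\lambda^A=0$. They form a linear system with matrix $da$ and known right-hand side. This proves (a) and (b).

By Lemma 3.4, the same conditions say that the de Rham class of a differential of the second kind annihilates $A$. The de Rham class of an algebraic family of such differentials is algebraic. This proves (c). ∎

## 4. Transformations of the free energies

### 4.1. The free energy

Extend $A$ flatly, and let $\hat b_i=b_i+2\pi i\hbar P_{B_i}$. This operator inserts $\int_{B_i}\mathcal J$.

**Proposition 4.1.** *We have*
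$$\hbar^2\nabla_j\lambda^A=(\hat b_j-\langle\hat b_j\rangle)\lambda^A.\tag{4.1}$$
*Locally on $\mathcal B$ there is a series $\mathcal F^A=\sum_{k\ge0}\hbar^{2k-2}F^A_k$ with $\hbar^2\partial_j\mathcal F^A=\langle\hat b_j\rangle$.*

*Proof.* Conditions (B1) and (B2) do not involve $\varphi$, and $\hbar\nabla$ preserves $\mathcal V_\varphi$. So $\hbar\nabla_j\lambda^A$ is a block.

By (2.3), $\nabla$ commutes with $a_i+\hbar\hat x_i$ and with $\hat b_i$. Differentiating $(a_i+\hbar\hat x_i)\lambda^A=a_i\lambda^A$ gives
$$\hat x_i\,\hbar\nabla_j\lambda^A=\delta_{ij}\lambda^A .$$
By Lemma 3.2, the difference of the two sides of (4.1) is therefore killed by all $\hat x_i$. It vanishes on $\emptyset$, so it is zero by Theorem 3.3.

Consequently $\hbar^2\partial_j\langle\hat b_i\rangle=\langle\hat b_i\hat b_j\rangle-\langle\hat b_i\rangle\langle\hat b_j\rangle$, which is symmetric in $i,j$. Only even powers of $\hbar$ occur, by Lemma 3.5. ∎

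We call the $F_k^A$ the *free energies*. They are defined up to constants, and $F_0^A$ is the Seiberg–Witten prepotential.

For $v=v_i\partial_i\in T_\varphi\mathcal B\subset H_\varphi$, put $\xi(v)=v_i\xi_i=2\pi iP_v$. These operators commute, do not depend on $A$, and satisfy $[\hat x_i,\xi_j]=\delta_{ij}$. Define
$$\psi^A(v)=\langle e^{\xi(v)}\rangle .$$

**Lemma 4.2.** *We have*
$$\log\psi^A(v)=\sum_{s\ge1,\ 2k-2+s>0}\frac{\hbar^{2k-2+s}}{s!}\,\partial_v^sF_k^A .$$
*In particular, $\psi^A\in1+\hbar\,\mathbb C[v][[\hbar]]$.*

*Proof.* By (4.1), $\hat b_j$ acts on $e^{\mathcal F^A}\lambda^A$ as $\hbar^2\nabla_j$. Hence
$$\langle e^{v_j\hat b_j/\hbar}\rangle=\exp\big(\mathcal F^A(a+\hbar v)-\mathcal F^A(a)\big).$$
By (2.1), $\hat b_j=b_j+\hbar(\xi_j+2\pi i\tau_{jl}\hat x_l)$. The Baker–Campbell–Hausdorff formula turns the left side into $e^{v_jb_j/\hbar+\pi i\tau_{jl}v_jv_l}\psi^A(v)$. The prefactor accounts for the first two derivatives of $F_0^A$. ∎

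### 4.2. Changing the polarization

Every polarization $A'$ at $\varphi$ is spanned by vectors $A_i-2\pi iS^{ij}\partial_j$, for a unique symmetric matrix $S$. These are the fiber coordinates on $\mathcal P$ used in the introduction.

**Theorem 4.3.** *We have*
$$\psi^{A'}(v)=C\,\exp\Big(\tfrac12S^{ij}\partial_{v_i}\partial_{v_j}\Big)\psi^A(v),\tag{4.2}$$
*where $C\in1+\hbar\,\mathbb C[[\hbar]]$ is fixed by $\psi^{A'}(0)=1$.*

*Proof.* For a multi-index $I$, the commutation relations give
$$\Phi(\xi^I\lambda^A)=(x+\partial_v)^I\psi^A|_{v=0}.$$
By Lemma 4.2, any given coefficient of this series vanishes for $|I|$ large. Since $\Phi$ is a homeomorphism, the series
$$\lambda'=\exp(\tfrac12S^{ij}\xi_i\xi_j)\lambda^A$$
converges in $\mathcal C_\varphi$.

The block $\lambda'$ is killed by the operators $\hat x_i-S^{ij}\xi_j$, which are the quantum periods of $A'$. Also $\lambda'(\emptyset)=1+O(\hbar)$. So $\lambda^{A'}=\lambda'/\lambda'(\emptyset)$. Now apply $e^{\xi(v)}$ and evaluate on $\emptyset$. ∎

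If $A'=\mathsf cB+\mathsf dA$ comes from a symplectic change of basis, then (2.1) gives
$$S=-\frac1{2\pi i}(\mathsf c\tau+\mathsf d)^{-1}\mathsf c.\tag{4.3}$$
With this $S$, formula (4.2) is the stationary phase expansion of the metaplectic transform of $e^{\mathcal F^A}$; see [ABK]. This is what we mean by a formal Fourier transform.

## 5. Anti-holomorphic completion

For $s\ge1$ and $2k-2+s>0$, let $\mathsf F_{k,s}(\varphi,A)$ be the tensor $\partial_a^sF_k^A$ at $\varphi$.

**Theorem 5.1.** *The tensors $\mathsf F_{k,s}$ are quasi-modular and satisfy (1.2). If $D=\emptyset$ and $k\ge2$, then the constants can be chosen so that $F_k^A$ is the restriction of a regular function $\mathsf F_{k,0}$ on $\mathcal P$, and*
$$\frac{\partial\mathsf F_{k,0}}{\partial S^{ij}}=\frac12\Big(\mathsf F_{k-1,2}(\partial_i,\partial_j)+\sum_{l=1}^{k-1}\mathsf F_{l,1}(\partial_i)\,\mathsf F_{k-l,1}(\partial_j)\Big).\tag{5.1}$$

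*Proof.* The operator $\xi(v)$ pairs the de Rham class of a differential of the second kind with the class of $\partial_vy$. So it preserves algebraic families of blocks. By Lemmas 3.6(c) and 4.2, the $\mathsf F_{k,s}$ are regular on $\mathcal P$.

We have $\log\psi^A(v)=\sum_k\hbar^{2k-2}\mathsf F_k(\hbar v)$. Differentiating (4.2) in $S$ gives (1.2).

If $D=\emptyset$, the construction commutes with rescaling $(\hbar,y)$. For the Euler field $\mathsf e=a_i\partial_i$ and $s\ge1$, this gives
$$\mathsf F_{k,s+1}(\mathsf e,\dots)=(2-2k-s)\,\mathsf F_{k,s}(\dots).$$
So $\mathsf F_{k,0}=\mathsf F_{k,1}(\mathsf e)/(2-2k)$ is a valid choice of $F_k^A$. Evaluating the linear term of (1.2) at $v=\mathsf e$ gives $2-2k$ times (5.1). ∎

We now pass to the complex conjugate polarization. This way of restoring modular invariance is due to [ABK]. It was developed for Saito–Givental theory by Milanov–Ruan [MR], and in general form by Coates–Iritani [CI].

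**Corollary 5.2.** *Take a real symplectic basis and apply (4.2) with $S=(4\pi\operatorname{Im}\tau)^{-1}$. The resulting tensors are polynomials in $(\operatorname{Im}\tau)^{-1}$ with holomorphic coefficients and constant terms $\partial_a^sF_k^A$. They do not depend on the basis. In particular, they are invariant under monodromy.*

*Proof.* The subspace $\overline{T_\varphi\mathcal B}$ is spanned by $B-\bar\tau A$. By (4.3) it corresponds to the given $S$. So the tensors in question are $\mathsf F_{k,s}(\varphi,\overline{T_\varphi\mathcal B})$. ∎

## 6. Relating to Virasoro blocks

In this section $\mathfrak g=\mathfrak{sl}_2$ and $|\alpha|^2=2$, and we identify $y\alpha\in\mathfrak h$ with $y\in\mathbb C$. Then
$$\varphi=y^2,\qquad U=J^2+\epsilon\,\partial J,\qquad J(z)J(w)\sim\tfrac12\hbar^2(z-w)^{-2}.$$
We write $\simeq$ for equality up to a linear function of the momenta in order $\hbar^0$.

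### 6.1. The three-punctured sphere

Place momenta $\mu_1,\mu_2,\mu_3$ at $0,1,\infty$. Then $\mathcal B$ is a point, and the normalized block is the usual three-point block. Its $u$-correlators are polynomial in $\mu$, so they are regular in $\hbar$ for all $\mu$.

Let $p_i^\pm$ be the points of the rational curve $\widetilde\Sigma$ at which $y$ has residue $\pm\mu_i$. Integrals ending at these points are regularized by removing the logarithmic divergence.

**Proposition 6.1.** *We have*
$$\int_{p_1^-}^{p_1^+}\langle\mathcal J\rangle\simeq\hbar^2\frac\partial{\partial\mu_1}\Big(\sum_{\pm,\pm}G(\mu_1\pm\mu_2\pm\mu_3)-\frac12\sum_\pm G(2\mu_1\pm\epsilon/2)\Big).$$

*Proof.* Let
$$R(\mu)=\sum_l\hbar^lR_l(\mu)=\int_{p_2^+}^{p_1^+}\langle J^p\rangle .$$
For $l\ge2$ the integrand has no residues, by (2.4) and Lemma 3.4. So $R_l$ is independent of the path.

Suppose that $\mu_1,\mu_2>0$ and $\mu_3=\mu_1+\mu_2$. Then $y$ becomes $y_0=\mu_1/z+\mu_2/(z-1)$. Integrating along a semicircle from $1$ to $0$ shows that all $R_l$ are holomorphic near this locus.

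Assume $\kappa,\hbar>0$. For an integer $L\ge0$, put
$$\mu_3=\mu_1+\mu_2+\epsilon/2+L\epsilon_1,\qquad \nu_i=\mu_i+\epsilon/2 .$$
The three-point block is then given by the Dotsenko–Fateev integral [DF]. That is, we take the free field with mean
$$\frac{\nu_1}z+\frac{\nu_2}{z-1}+\sum_{i=1}^L\frac{\epsilon_1}{z-x_i},$$
and average over $x\in[0,1]^L$ with the weight
$$\prod_ix_i^{2\kappa\nu_1/\hbar}(1-x_i)^{2\kappa\nu_2/\hbar}\prod_{i<j}|x_i-x_j|^{2\kappa^2}.$$
Indeed, the insertions at $x_i$ have conformal weight one, so they contribute only total derivatives to the Ward identities.

Laplace's method expands these correlators into a $\mathbb C[[\hbar]]$-valued system on $\Pi_{y_0}$, which extends the block. By (2.3), changing the background by $O(\hbar)$ does not change $J^p$. So $\langle J^p\rangle$ is the expansion of the averaged mean. After subtracting the two simple poles, the expansion is uniform on the semicircle.

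Let $I_L$ be the total mass of the weight. Integrating along the semicircle gives
$$R=\tfrac12\hbar^2(\partial_{\mu_1}-\partial_{\mu_2})\log I_L,$$
up to a constant linear combination of $\mu_1,\mu_2,\mu_3,\hbar$.

By Selberg's formula [Se], $I_L$ is a function of $\mu_1+\mu_2$ times
$$\prod_{i=1,2}\ \prod_{l=1}^L\Gamma\big(\kappa(2\mu_i+l\epsilon_1)/\hbar\big).$$
By Stirling's formula, $G(x+\epsilon_1/2)-G(x-\epsilon_1/2)$ is the expansion of $\log\Gamma(\frac12+\kappa x/\hbar)$, up to an affine function of $x$. The sums over $l$ telescope, and the affine terms are killed by $\partial_{\mu_1}-\partial_{\mu_2}$. With the same ambiguity as before, we get
$$R=\hbar^2\big(G'(\mu_1-\mu_2+\mu_3)-G'(\mu_2-\mu_1+\mu_3)-G'(2\mu_1+\tfrac\epsilon2)+G'(2\mu_2+\tfrac\epsilon2)\big).$$

Each coefficient of $\hbar$ in this identity is polynomial in $L$. Hence the identity holds for the Taylor series in $\mu_3-\mu_1-\mu_2$, and so for all $\mu$ by analytic continuation. It holds for all $\kappa$, since each coefficient is a Laurent polynomial in $\kappa$.

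Changing the sign of $\mu_1$ exchanges $p_1^\pm$. So the integral of $\langle J^p\rangle$ from $p_1^-$ to $p_1^+$ is
$$R(\mu_1,\mu_2,\mu_3)-R(-\mu_1,\mu_2,\mu_3).$$
Outside order $\hbar^1$ this is also the integral of $\langle\mathcal J\rangle$, because the involution of $\widetilde\Sigma$ exchanges the endpoints. Since $\hbar^2G'(-x)\simeq-\hbar^2G'(x)$, we obtain the formula. In order $\hbar^1$ both of its sides vanish. ∎

### 6.2. The sewing limit

Let $\Sigma_q$ be obtained by the identifications $z_ez_e'=q_e$, where $z_e,z_e'$ are Möbius coordinates at the punctures of the spheres. The *thick part* is the complement of small fixed discs around the nodes of $\Sigma_0$.

Let $\varphi_0$ be the differential on $\Sigma_0$ with momenta $(a,m)$. In the thick part, choose small circles $C_e=\{|z_e|={\rm const}\}$ enclosing no zeros of $\varphi_0$. With coefficients $\alpha/2$, they define cycles $A_e$.

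The spaces $H^0(\omega_{\Sigma_q}^2(D))$ form a vector bundle over the $q$-polydisc, and $H^1$ vanishes on all fibers. At $q=0$ a section is determined by its leading coefficients at the nodes, so $da$ is invertible there. Hence there is a holomorphic family $\varphi_q$ with $A$-periods $a$. It is regular when all $q_e$ are small and non-zero.

**Theorem 6.2.** *We have $\hbar^2\partial_{a_e}\log Z\simeq\hbar^2\partial_{a_e}\mathcal F^A$ for all $e$. Moreover, $\hbar^2\log\mathfrak F$ is a power series in $\hbar^2$ whose coefficients are holomorphic near $q=0$.*

*Proof. Step 1: comparison of correlators.* The induction of Lemma 3.6 applies to the family $\Sigma_q$, with $E=\omega^2(D)$. It shows that the correlators of $\lambda^A$ in the thick part extend holomorphically to $q=0$.

Let $\sigma$ be the system of sewn correlators. It is obtained by contracting three-point correlators with the inverse Gram matrices of the Verma modules, with weight $q_e^l$ at level $l$. Thus $\sigma(\emptyset)=\mathfrak F$. We claim that
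$$\sigma=\mathfrak F\cdot\lambda^A\tag{6.1}$$
as power series in $q$.

Work modulo a fixed power of the ideal $(q)$. Over $\mathbb C((\hbar))$ the Verma modules are irreducible, so they are the Fock modules of Appendix A. The three-point functional is unique, so it is regular in $\hbar$ on the lattice constructed there. That lattice is preserved by the modes of $\mathcal V_{\varphi_0}$.

Only finitely many descendants occur in $\sigma$, and $\varphi_q-\varphi_0$ is nilpotent. Therefore the correlators of $(U-\varphi_q)/\hbar$ in $\sigma$ have poles in $\hbar$ of bounded order, independently of the number of insertions.

So $\mathcal J$ can be inserted in $\sigma$. By (2.3) it is the same field for $\varphi_q$ and for $\varphi_0$. By (2.4) its zero mode acts on the whole Fock module as $a_e$. Thus $P_{A_e}\sigma=0$.

In each variable, both sides of (6.1) are formal quadratic differentials on $\Sigma_q$. This means that their expansions $\sum c_lz_e^{-l-2}dz_e^2$ and $\sum c_l'(z_e')^{-l-2}(dz_e')^2$ satisfy $c_l=q_e^lc'_{-l}$. For $\sigma$ this is the relation $L_lq^{L_0}=q^{L_0+l}L_l$.

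Suppose that (6.1) fails. Take the first non-zero coefficient of the difference, ordering by $(k,s)$ and then by the degree in $q$. It has $s\ge1$. By (T), in its first variable it is a section of $\omega_{\Sigma_0}^2(D)$ with zero $A$-periods. So it vanishes, a contradiction.

*Step 2: dependence on $q$.* Put
$$Z^\circ=\mathfrak F\prod_eq_e^{\Delta(a_e)},\qquad \ell_e=\frac1{2\pi i}\oint_{C_e}wU(w)\,dw .$$
In the sewn correlators, including the factor $\prod q_e^{\Delta(a_e)}$, the operator $\hbar^2q_e\partial_{q_e}$ inserts $\ell_e$. Hence (6.1) gives
$$\hbar^2q_e\partial_{q_e}\log Z^\circ=\langle\ell_e\rangle,\qquad \hbar^2q_e\partial_{q_e}\langle\mathcal J(z)\rangle=\langle\ell_e\,\mathcal J(z)\rangle-\langle\ell_e\rangle\langle\mathcal J(z)\rangle.\tag{6.2}$$
Since $\mathfrak F$ is even in $\hbar$, the first identity proves the assertion about $\log\mathfrak F$. The second continues analytically up to $C_e$, with $z_e$ held fixed on one side and $z_e'$ on the other.

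We claim that
$$q_e\partial_{q_e}\langle\hat b_f\rangle=\partial_{a_f}\langle\ell_e\rangle.\tag{6.3}$$
By (6.2) and (4.1), both sides come from integrating the connected correlator of $wT(w)/2\pi i$ and $\mathcal J(z)$ over $C_e\times B_f$. Only the crossings need attention.

Write $\langle\mathcal J\rangle=\eta(z)dz$ in the coordinate $z=z_e$, and let $B_f$ cross $C_e$ inwards at $z_*$. On the left side, the endpoint $z'_e=q_e/z_*$ moves with $q_e$ and contributes $z_*\eta(z_*)$.

On the right side, the $z$-integration is performed first. For a segment ending at an interior point $z_1$, the singular term (2.5) then contributes $z_1\eta(z_1)$. In the opposite order it contributes $z_1\eta(z_1)-z_*\eta(z_*)$. The two corrections agree, which proves (6.3).

Consequently $\langle\hat b_f\rangle-\hbar^2\partial_{a_f}\log Z^\circ$ is independent of $q$.

*Step 3: the constant term.* Up to $A$-cycles and loops around punctures, $B_f$ is the following loop on $\widetilde\Sigma$, with coefficient $\alpha/2$. It runs from $p^-$ to $p^+$ on one side of the neck $f$, crosses the neck, runs from $p^-$ to $p^+$ on the other side, and returns.

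On the neck, Laurent decomposition gives
$$\langle\mathcal J\rangle=a_f\frac{dz_f}{z_f}+h(z_f,q)\,dz_f+\tilde h(z_f',q)\,dz_f' .$$
The functions $h,\tilde h$ are Cauchy integrals over circles in the thick part, so they are holomorphic at $q=0$.

Therefore $\langle\hat b_f\rangle-2a_f\log q_f$ tends to the sum of two integrals of the kind computed in Proposition 6.1. Their sum is $\hbar^2\partial_{a_f}$ of the $G$-terms in (1.1). ∎

**Corollary 6.3.** *The derivatives $\partial_a^sF_k$ in Theorem 1.1 continue analytically along every path of regular pairs $(\Sigma,\varphi)$. The partition functions of any two pants decompositions are related by such a continuation, followed by the transformation (4.2)–(4.3).*

*Proof.* A real Lagrangian subspace remains a polarization under parallel transport, so Lemma 3.6(a) applies along the whole path. The regular pairs form the complement of a proper analytic subset in an affine bundle over Teichmüller space, so they form a connected space. Now use Theorems 6.2 and 4.3. ∎

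## 7. The conifold limit

We return to arbitrary $\mathfrak g$. Suppose that $\varphi_0$ is regular except at one point of $\Sigma$, where only one pair of roots $\pm\alpha$ vanishes and $(\alpha,y)^2$ has a double zero. Choose the sheet so that $\alpha$ is simple.

Let $A_1$ be the boundary of a small disc around this point, with coefficient $\alpha/(\sqrt2|\alpha|)$, and put $t=a_1$. We call $\varphi_0$ a *conifold point* if $dt\ne0$ there.

The kernel of $dt$ is the space of equivariant holomorphic forms on the normalization of $\widetilde\Sigma$. Choose a real symplectic basis $A_i,B_i$, $2\le i\le N$, for the normalization, supported outside the disc. Then $a_1,\dots,a_N$ are coordinates at $\varphi_0$. We call the resulting polarization *adapted*.

**Theorem 7.1.** *In an adapted polarization, all coefficients of $\mathcal F^A-G(t)$ are holomorphic at $\varphi_0$. Here $G$ is taken with $\kappa$ replaced by $\sqrt2\kappa/|\alpha|$.*

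We first prove a local statement for the Virasoro algebra. By [HM, Prop. 3.1], any holomorphic deformation of a double zero can be brought to the form
$$\varphi=(z^2+2t)\,dz^2$$
by a coordinate change that is holomorphic in the parameters. Let $C$ be a path on the double cover joining the two preimages of a boundary point. We orient it so that $\int_Cy-t\log t$ is holomorphic.

**Lemma 7.2.** *Let $\lambda$ be a holomorphic family of correlators on the disc satisfying (B1), $\lambda(\emptyset)=1$ and $P_{A_1}\lambda=0$. Then the coefficients of $\int_C\lambda(\mathcal J-y)$ are meromorphic in $t$, and their polar parts do not depend on $\lambda$.*

*Proof.* Consider a form $\theta=f(z,t)y^{-2l-1}dz$ with $f$ holomorphic. Its integral over $C$ is the sum of a meromorphic function and a constant multiple of $\log t\oint_{A_1}\theta$. This proves the first claim.

Let ${\rm pol}(\theta)$ be the polar part of the meromorphic function. The map ${\rm pol}$ is linear over functions of $t$, and it kills the forms $d(fy^{-2l-1})$ and $f\,dz/y$. Its pole order is bounded in terms of $l$. So it depends only on a finite jet of $f$, and it extends to formal and vector-valued $f$.

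Let $V$ be the fiber of $\mathcal V_\varphi$ at $z=0$, completed in $t$ and $\hbar$. After expanding $y$ in powers of $t/z^2$, the zero mode $P$ of $(\mathcal J-y)/\hbar$ acts on $V$. It commutes with the modes of $u$.

Modulo $(t,\hbar)$ we have
$$[u_{(l)},u_{(l')}]=(l-l')\,\delta_{l+l'+2,0},\qquad P=\tfrac12u_{(-1)}+{\rm const}.$$
In particular $P$ is injective modulo $(t,\hbar)$. So $V'=V/PV$ is flat over $\mathbb C[[t,\hbar]]$, with reduction $\mathbb C[u_{(-2)},u_{(-3)},\dots]$.

On this reduction the $u_{(l)}$, $l\ge0$, act as non-zero multiples of all the partial derivatives. Their common kernel is therefore spanned by the vacuum. By induction on the length, their common kernel in $V'\otimes Q$ is $|0\rangle\otimes Q$ for every $\mathbb C[[t,\hbar]]$-module $Q$ of finite length.

Modulo any power of $\hbar$, put
$$w={\rm pol}\big(\hbar^{-1}(\mathcal J-y)(z)|0\rangle\,dz\big).$$
By (2.5), for $l\ge0$,
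$$u_{(l)}w={\rm pol}\big(d(z^l\mathcal J(z)|0\rangle)\big)=0 .$$
Hence the image of $w$ modulo $P$ is a universal multiple of $|0\rangle$. The correlators at $z=0$ define a functional on $V$ that kills $PV$ and equals $1$ on $|0\rangle$. Its value on $w$ is therefore independent of $\lambda$. ∎

*Proof of Theorem 7.1.* First apply Lemma 7.2 to the three-punctured sphere, with $t=\mu_1+\mu_2+\mu_3$. Here $A_1$ is homologous to a sum of loops around the punctures, so $P_{A_1}\lambda=0$. The path from $p_1^-$ to $p_1^+$ passes once along $C$. By Proposition 6.1, the universal polar parts are those of $\hbar^2G'(t)$.

In the general case, $\lambda^A$ is holomorphic at $\varphi_0$ by Lemma 3.6(b). Hence $\langle\hat b_i\rangle$ is holomorphic for $i\ge2$. The cycle $B_1$ is the sum of $C$ and a chain outside the disc.

By Lemma 2.1, $\lambda^A$ defines correlators of ${\rm Vir}_\alpha$ on the disc. This is the Virasoro algebra of Section 6 with parameter $\sqrt2\kappa/|\alpha|$. By (2.4), its field $\mathcal J$ differs from the corresponding component of the field $\mathcal J$ of $\mathcal W$ by a total derivative, since the other roots do not vanish on the disc. This derivative contributes nothing on $A_1$, and only holomorphic boundary terms on $C$.

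Lemma 7.2 now shows that $\langle\hat b_1\rangle-\hbar^2G'(t)$ is holomorphic. So $\mathcal F^A-G(t)$ has holomorphic gradient. ∎

This completes the proof of Theorems 1.1 and 1.2. On closed curves it also justifies the method of direct integration used in [HKK].

**Corollary 7.3.** *Let $\mathfrak g=\mathfrak{sl}_2$, $n=0$ and $g\ge4$. Given $F_0$ and $F_1$, the functions $\mathsf F_{k,0}$, $k\ge2$, are uniquely determined by (5.1), the gap, and homogeneity of degree $2-2k$.*

*Proof.* By induction on $k$, two solutions differ by a function of $\varphi$ alone, which is holomorphic at all regular and conifold points.

For $g\ge4$, the sections of $K^2$ separate all subschemes of length four. So the remaining points of $\mathcal B$ have codimension at least two. By Hartogs' theorem the difference is entire. It has negative degree, so it vanishes. ∎

## Appendix A. Existence of blocks

We prove Proposition 3.1. The lifting argument is similar to the one for quantum Airy structures [KS].

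### A.1. Invariant functionals

Choose a finite non-empty set $D'\supset D$ and a rational function $z$ that is a local coordinate at every point of $\Sigma'=\Sigma\setminus D'$.

For $x\in D'\setminus D$, let $M_x$ be the fiber of $\mathcal V_\varphi$ at $x$. It is a lattice in the vacuum module. For $x\in D$, take the Fock module with $\beta_0=m_x/\hbar+\varrho$. Let $M_x$ be the $\mathbb C[\hbar]$-lattice generated from the highest vector by the modes of $j=\beta-y/\hbar$. In both cases the modes of $\mathcal V_\varphi$ preserve $M_x$. Put $M=\bigotimes_xM_x$.

For an algebraic section $X$ of $\mathcal V_\varphi$ on $\Sigma'$, let
$$O(X)=\sum_{x\in D'}{\rm Res}_x\,X(z)\,dz\ \in{\rm End}\,M.$$
We use the standard construction of correlation functions [FB, Ch. 9–10]. It states that if a functional on a tensor product of modules kills the images of all such operators, then its matrix coefficients are the expansions of meromorphic correlators satisfying (B1), with poles only on $D'$ and the diagonals.

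Apply this, coefficientwise in $\hbar$, to invariant $\mathbb C[\hbar]$-linear functionals $M\to\mathbb C[[\hbar]]$ and to the product of the highest vectors. The resulting correlators are regular on $D'\setminus D$. They satisfy (B2) and property (b), by the definition of $M_x$.

Let $\mathcal C'$ be the space of blocks obtained in this way. It is closed, because it is a continuous image of a linearly compact space. It remains to prove (a).

Let $I\subset M$ be the span of the images of the operators $O(fu_i)$, where $f$ is regular on $\Sigma'$.

**Lemma A.1.** *We have $O(X)M\subset I$ for all $X$.*

*Proof.* Use induction on the number of factors in a monomial. For scalars, the claim is the residue theorem.

Let $X=f\cdot u_{i(-l-1)}X'$ with $l\ge0$. Since $\Sigma'$ is affine, there is a function $K(z,w)$ on $\Sigma'\times\Sigma'$, regular off the diagonal, which agrees with $f(w)(z-w)^{-l-1}$ to any prescribed order along the diagonal. Take this order larger than that of the pole of $u_i(z)X'(w)$. The Borcherds identity gives
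$$O(X)=\sum_{x,x'\in D'}\Big({\rm Res}_{z=x}{\rm Res}_{w=x'}\,K\,u_i(z)X'(w)-{\rm Res}_{w=x'}{\rm Res}_{z=x}\,K\,X'(w)u_i(z)\Big).$$

Apply this to a vector of $M$, and expand $K$ in the variable of the inner residue. The coefficients are regular on $\Sigma'$ in the other variable. So the first term is a finite sum of vectors in $O(f'u_i)M$, and the second is a finite sum of vectors in $O(f'X')M$, with $f'$ regular on $\Sigma'$. ∎

### A.2. The size of the coinvariants

Filter $\bar M=M/\hbar M$ by the number of factors. The associated graded space is the symmetric algebra on the polar parts of $K\otimes E^\vee$ at the points of $D'$. At a puncture, this uses the invertibility of $dP$ at $m_x$.

Let $O_a$ be the operators $O(fu_i)$ corresponding to a basis of $\Gamma(\Sigma',K\otimes E^\vee)$. The symbol of $O_a$ is multiplication by the polar part of the corresponding section. These polar parts are linearly independent, because $H^0(K\otimes E^\vee)=0$. The quotient by their span is $H^1(K\otimes E^\vee)=H^0(E)^*$.

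By (2.2) and the residue theorem, $[O_a,O_b]=\hbar\,O(X_{ab})$ for some sections $X_{ab}$. So the $O_a$ commute on $\bar M$. By the statement about symbols, $\bar M$ is a free module over the polynomial ring $\mathbb C[O_a]$. In particular,
$${\rm gr}\,\big(M/(I+\hbar M)\big)={\rm Sym}\,H^0(E)^*.\tag{A.1}$$

**Lemma A.2.** *The module $M/I$ has no $\hbar$-torsion.*

*Proof.* Suppose $\hbar w=\sum O_aw_a$. By freeness, the reduction of this relation modulo $\hbar$ is a Koszul relation. That is, $w_a=\sum_bO_bw_{ab}+\hbar w_a'$ with $w_{ab}=-w_{ba}$. Then
$$w=\tfrac12\sum O(X_{ab})w_{ab}+\sum O_aw_a',$$
which lies in $I$ by Lemma A.1. ∎

It follows that every functional on $M/(I+\hbar M)$ lifts to a $\mathbb C[\hbar]$-linear functional $M/I\to\mathbb C[[\hbar]]$. By Lemma A.1 the lift is invariant.

Given an element of ${\rm Sym}^sH^0(E)$, use (A.1) to choose a functional that vanishes in filtration degrees less than $s$ and is given by this element in degree $s$. The block of its lift has the required first coefficient. This proves (a). ∎
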